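\documentclass[12pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Stek}{\operatorname{Stek}}
\newcommand{\Tr}{\operatorname{Tr}}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\e}{\varepsilon}

\begin{document}

\title{Steklov isospectral deformations of plane domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

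\begin{abstract}
We use conformal welding and the implicit function theorem to construct infinite-dimensional families of pairwise noncongruent plane domains with the same Steklov spectrum. The domains have real-analytic boundary, and such families occur in every $C^\infty$ neighborhood of every smooth bounded simply connected domain. For certain strictly convex domains we determine the entire isospectral class: it is homeomorphic to the product of an infinite-dimensional torus and a Cantor set. We also obtain infinite-dimensional families of domains with the sloshing spectrum of a half-disk, and of isospectral boundary densities on the disk. The previously known Steklov isospectral plane domains came in pairs.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\noindent When a spectrum fails to determine a geometric object, one wants to know how large the set of objects with a given spectrum can be. Constructions based on finite groups give finite sets. Continuous isospectral deformations are much rarer, and the familiar ones require high dimension and a continuous group of symmetries. In this article we show that for the Steklov problem they exist among domains in the Euclidean plane, and that they can have infinitely many parameters.

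\subsection{Steklov eigenvalue problems}
A \emph{smooth domain} will mean a bounded connected open set $\Omega\subset\C$ with $C^\infty$ boundary. Given a density $\rho\ge0$ on $\partial\Omega$, we write $\Stek(\Omega,\rho)$ for the eigenvalues $\sigma$, with multiplicity, of the problem
\[
\Delta u=0\ \text{ in }\Omega,\qquad \partial_\nu u=\sigma\rho u\ \text{ on }\partial\Omega .
\]
For $\rho\equiv1$ we obtain the \emph{Steklov spectrum} $0=\sigma_0<\sigma_1\le\sigma_2\le\cdots$ of $\Omega$, which is the spectrum of the Dirichlet-to-Neumann operator. If $\rho$ equals $1$ on part of the boundary and $0$ on the rest, we obtain the \emph{sloshing problem}. See \cite{GP,CGGS} for surveys.

The Steklov spectrum determines the number and the lengths of the boundary components \cite{GPPS}, and it characterizes the disk \cite{Edw,GPPS}. Isospectral sets of smooth domains are precompact in the $C^\infty$ topology, by Jollivet and Sharafutdinov \cite{JSb} in the simply connected case and by Jin and Wang \cite{JW} in general.

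In the other direction, Gordon, Herbrich and Webb \cite{GHW} adapted the Sunada method and the torus action method to the Steklov problem. They obtained continuous families of isospectral nonflat metrics on balls of dimension at least $8$. In dimension two they obtained pairs of nonplanar flat surfaces, pairs of plane domains with isospectral sloshing problems, and pairs of isospectral densities. Recently Hu, Shi and Tang \cite{HST} applied the Sunada method to branched covers of the disk and produced pairs of noncongruent Steklov isospectral plane domains, solving \cite[Open Problem 6]{GP}. Their domains are strictly convex, real-analytic and close to a disk. To our knowledge, no nontrivial Steklov isospectral deformation of a surface, and no infinite isospectral set of plane domains, has appeared in the literature.

\subsection{Isospectral deformations}
We prove the following results.
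\begin{itemize}
\item Every $C^\infty$ neighborhood of every simply connected smooth domain contains an infinite-dimensional real-analytic family of pairwise noncongruent, mutually Steklov isospectral domains with real-analytic boundary (Theorem~\ref{thm:dense}).
\item There are strictly convex real-analytic domains, arbitrarily close to a disk, whose full isospectral class among smooth domains, taken modulo congruence, is homeomorphic to $(S^1)^{\N}\times\{\pm1\}^{\N}$ (Theorem~\ref{thm:tori}).
\end{itemize}
For the other two-dimensional problems considered in \cite{GHW} we obtain:
\begin{itemize}
\item An infinite-dimensional family of convex plane domains with the sloshing spectrum of a half-disk (Theorem~\ref{thm:slosh}).
\item Infinite-dimensional families of inequivalent isospectral densities on the disk, near any given positive smooth density (Theorem~\ref{thm:density}).
\end{itemize}
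Malkovich and Sharafutdinov \cite{MS} asked how many densities on the disk can share a spectrum, and expected a generic density to be spectrally determined up to conformal equivalence. Our results show that this cannot hold on any nonempty open set of densities. They do not exclude its holding on a residual set.

The constructions rest on a count of parameters. Conformal welding describes a simply connected domain of perimeter $2\pi$ by complex coefficients $v_2,v_3,\dots$. The eigenvalues come in pairs, one pair near each positive integer $n$. When the coefficients decay exponentially, the center of the $n$th pair is governed by the coefficients of index near $n$, and its width by those of index near $2n$. The spectrum therefore imposes only three real conditions for every two complex coefficients. Most of our work goes into finding Banach spaces and base points for which this count is correct.

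Several of the tools come from earlier work. Faber polynomials and the Grunsky matrix \cite{Pom} are a standard way of writing the Neumann--Poincar\'e operator as a matrix; see for example \cite{JL}. The reduction of a pair of eigenvalues to a $2\times2$ matrix is modelled on the treatment of the spectral gaps of Hill's operator, as in \cite{Pos}, and Theorem~\ref{thm:tori} recalls the isospectral tori of McKean and Trubowitz \cite{MT}. The passage between densities and domains by a conformal map is classical and is also used in \cite{HST}.

\subsection{Other eigenvalue problems}
The manifolds of \cite{GHW} remain isospectral when harmonic functions are replaced by solutions of $\Delta u=\alpha u$, and hence are also Robin isospectral. Our method depends on conformal invariance. We make no claim for $\alpha\ne0$ or for the Robin problem.

\bigskip
Section~\ref{sec:weld} introduces the welding coordinates, and Section~\ref{sec:pairs} computes the pairs of eigenvalues in these coordinates. The deformation theorem is proved in Section~\ref{sec:def}. Section~\ref{sec:ex} contains the examples near the disk and does not depend on Section~\ref{sec:def}. Densities are treated in Section~\ref{sec:density}.

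\section{The welding method}\label{sec:weld}

\noindent Let $\DD$ be the unit disk and $\T=\{\zeta=e^{i\theta}\}$ its boundary, with the measure $d\theta/2\pi$. Put $D=-i\,d/d\theta$ and $N=|D|$, and let $L^2_0\subset L^2(\T)$ be the functions of mean zero.

We scale all simply connected smooth domains to have perimeter $2\pi$. The congruence class of such a domain is described by its curvature as a function of arclength, an element of the Hausdorff space $C^\infty(\T)/O(2)$. This defines the $C^\infty$ topology. A family of domains is \emph{real-analytic} if the curvature, as an element of $C^j(\T)$, depends real-analytically on the parameter for every $j$.

\begin{defn}
Let $\cS$ be the set of smooth embeddings $f$ of $\{|\zeta|\ge1\}$ in $\C$ of the form
\[
f(\zeta)=\zeta+\sum_{k\ge2}v_k\zeta^{1-k}.
\]
Let $K_f$ be the domain bounded by $f(\T)$. Choose a holomorphic function $h$ on $K_f$ with $\Re h\circ f=-\log|f'|$ on $\T$, and a primitive $H_f$ of $e^h$. Then $\gamma_f=H_f\circ f|_\T$ is a closed curve of unit speed, well defined up to a rigid motion. If it is simple, it bounds a domain $\Omega_f$, and $H_f:K_f\to\Omega_f$ is a conformal bijection by the argument principle.

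For $u\in C^\infty(\T)$ let $U$ be the harmonic function on $K_f$ with $U\circ f=u$, and put $\Lambda_fu=|f'|\,(\partial_\nu U)\circ f$.
\end{defn}

By conformal invariance, $\Lambda=\Lambda_f$ is the Dirichlet-to-Neumann operator of $\Omega_f$ in the arclength parameter. It is self-adjoint with domain $H^1(\T)$, whether or not $\gamma_f$ is simple. The Cauchy--Riemann equations give $\Lambda u=Du$ if $U$ is holomorphic and $\Lambda u=-Du$ if $U$ is antiholomorphic. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\langle(\Lambda+D)u,u\rangle=\frac2\pi\int_{K_f}|\partial U|^2\,dA\ge0,
\end{equation}
where $\partial$ is the complex derivative.

We use the smooth conformal welding theorem \cite{Kir}: for every orientation-preserving smooth diffeomorphism $\varphi$ of $\T$ there are $f\in\cS$ and a conformal bijection $\chi:K_f\to\DD$, smooth up to the boundary, with $\chi\circ f=\varphi$ on $\T$.

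\begin{lem}\label{lem:coord}
\begin{enumerate}
\item Every simply connected smooth domain of perimeter $2\pi$ is of the form $\Omega_f$.
\item $\Omega_f$ and $\Omega_g$ are congruent if and only if, for some $\omega\in\T$, the coefficient sequence of $g$ is $(\omega^kv_k)$ or $(\omega^k\bar v_k)$.
\item The curvature of $\gamma_f$ is $\kappa_f=1-(\Lambda_f+N)\log|f'|$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\gamma$ parametrize $\partial\Omega$ positively by arclength, let $\chi_\Omega:\Omega\to\DD$ be a Riemann map, and weld $\varphi=\chi_\Omega\circ\gamma$. The map $\chi_\Omega^{-1}\circ\chi$ carries $f|_\T$ to $\gamma$, so it is a possible choice of $H_f$.

(2) An orientation-preserving congruence induces a conformal map $K_f\to K_g$ with boundary values $f(\zeta)\mapsto g(\omega\zeta)$. The same formula extends it to the exterior of $K_f$. The extension is entire by Morera's theorem, and its expansion at infinity shows that it is multiplication by $\omega$. Thus $g(\omega\zeta)=\omega f(\zeta)$, which is the first alternative. Reflecting $\Omega_f$ replaces $f$ by $\overline{f(\bar\zeta)}$, which gives the second. The converse is clear.

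(3) The tangent angle of $\gamma_f$ is $\pi/2+\theta+\arg f'+\Im h\circ f$. Since $\log f'$ has only negative Fourier modes, the derivative of $\arg f'$ is $-N\log|f'|$. The derivative of $\Im h\circ f$ is $\Lambda(\Re h\circ f)=-\Lambda\log|f'|$.
\end{proof}

The next lemma bounds the coefficients by the spectrum, with no smallness assumption. The inequality \eqref{eq:stokes} is used in a related way in \cite{JSa,JW} to estimate the spectral zeta function.

\begin{lem}\label{lem:apriori}
The Steklov eigenvalues of $\Omega_f$ satisfy, for every $n\ge1$,
\[
4n^2|v_{n+1}|^2\le\sum_{j\ge n}(\sigma_{2j-1}+\sigma_{2j}-2j).
\]
\end{lem}

\begin{proof}
Since $\Lambda$ is real, $d_j=\langle(\Lambda-N)\zeta^{\pm j},\zeta^{\pm j}\rangle$ does not depend on the sign, and $d_j=\langle(\Lambda+D)\zeta^{-j},\zeta^{-j}\rangle\ge0$. The operator $\Lambda-N$ is smoothing \cite{Edw}, hence of trace class. Integrating the first variation formula for the eigenvalues of $N+t(\Lambda-N)$ on $L^2_0$ and summing gives
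\[
\sum_{j\ge1}(\sigma_{2j-1}+\sigma_{2j}-2j)=\Tr(\Lambda-N)=2\sum_{j\ge1}d_j .
\]
By the variational principle for sums of eigenvalues, the sum over $j<n$ on the left is at most $2\sum_{j<n}d_j$. Hence the sum over $j\ge n$ is at least $2d_n$.

The function $f|_\T$ corresponds to the identity function on $K_f$, so $(\Lambda+D)f=2Df$. Therefore $\langle(\Lambda+D)f,\zeta^{-n}\rangle=-2nv_{n+1}$ and $\langle(\Lambda+D)f,f\rangle\le2$. The Cauchy--Schwarz inequality for the form \eqref{eq:stokes} gives $4n^2|v_{n+1}|^2\le2d_n$.
\end{proof}

The Grunsky coefficients $b_{mn}=b_{nm}$ and the Faber polynomials $F_m$ of $f$ are defined by
\begin{equation}\label{eq:faber}
\log\frac{f(\zeta)-f(\eta)}{\zeta-\eta}=-\sum_{m,n\ge1}b_{mn}\zeta^{-m}\eta^{-n},\qquad
\log\frac{f(\zeta)-p}{\zeta}=-\sum_{m\ge1}\frac{F_m(p)}{m}\zeta^{-m}.
\end{equation}
Setting $p=f(\eta)$ gives $F_m(f(\eta))=\eta^m+m\sum_nb_{mn}\eta^{-n}$.

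Given $0<\e<1$, write $v_k=\e^kw_k$ and $b_{mn}=\e^{m+n}\beta_{mn}$. In the variables $X=\e/\zeta$ and $Y=\e/\eta$, the difference quotient in \eqref{eq:faber} is $1-W$, where
\[
W=\sum_{m,n\ge1}w_{m+n}X^mY^n,\qquad\text{so that}\qquad \beta:=\sum_{m,n\ge1}\beta_{mn}X^mY^n=-\log(1-W).
\]
Each $\beta_{mn}$ is thus a polynomial with real coefficients in finitely many $w_k$. In particular $\beta_{1n}=w_{n+1}$ and $\beta_{22}=w_4+w_2^2/2$.

Let $\cX$ be the Banach space of sequences with $\|w\|=\sup k^3|w_k|<\infty$. Let $\cA$ be the space of series $a=\sum_{m,n\ge1}a_{mn}X^mY^n$ with $\|a\|=\sup(m+n)^3|a_{mn}|<\infty$, so that $\|W\|=\|w\|$. We have $\sum_{m,n\ge1}(m+n)^{-3}<1/2$, and in each term of a product one factor carries at least half the total degree. Hence $\|aa'\|\le8\|a\|\,\|a'\|$. We shall work in two settings.

\begin{itemize}
\item[(I)] $\|w\|<1/16$, and $\e$ is smaller than a suitable absolute constant.
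\item[(II)] $\e$ is fixed, $f_0\in\cS$ extends univalently to a neighborhood of $\{|\zeta|\ge\e\}$, and $w$ lies in a sufficiently small ball of $\cX$ about the sequence $w^0$ of $f_0$.
\end{itemize}

In setting (II), $1-W^0$ is holomorphic and has no zeros near the closed unit bidisk. So the coefficients of $W^0$, of $\beta^0$ and of
\[
A=(1-W^0)^{-1}=\sum_{i,j\ge0}A_{ij}X^iY^j
\]
decay exponentially, and
\begin{equation}\label{eq:betaII}
\beta=\beta^0-\log\bigl(1-A(W-W^0)\bigr).
\end{equation}
In both settings, then, $w\mapsto\beta\in\cA$ is bounded and holomorphic. Also $1-W$ has no zeros in the bidisk, so $f$ is univalent on $\{|\zeta|>\e\}$. Thus $f\in\cS$, the function $h$ continues across the analytic curve $f(\T)$, and $\gamma_f$ is real-analytic.

Define an operator $B$ on $L^2_0$ by
\[
B\zeta^m=m\sum_{n\ge1}b_{mn}\zeta^{-n},\qquad B\zeta^{-m}=m\sum_{n\ge1}\bar b_{mn}\zeta^{n}\qquad(m\ge1).
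\]
Its entries decay exponentially, so $N^jB$ is of trace class for every $j$.

\begin{lem}\label{lem:DN}
In both settings $1+B$ is invertible, and on $L_0^2$
\[
\Lambda_f=N(1-B)(1+B)^{-1}=N-2NB(1+B)^{-1}.
\]
\end{lem}

\begin{proof}
For $m\ge1$ we have $(1+B)\zeta^m=F_m\circ f$. Hence $\Lambda(1+B)\zeta^m=D(1+B)\zeta^m=N(1-B)\zeta^m$. Complex conjugation gives the same identity for $\zeta^{-m}$, so $\Lambda(1+B)=N(1-B)$ on $H^1\cap L^2_0$. If $(1+B)u=0$, then $u$ is smooth and $(1-B)u=0$, so $u=0$. Since $B$ is compact, $1+B$ is invertible.
\end{proof}

Together with Lemma~\ref{lem:coord}(3), this shows that $\kappa_f\in C^j(\T)$ is a real-analytic function of $w$ for each $j$. In setting (I) it has three further consequences.
\begin{itemize}
\item As $\e\to0$, $\kappa_f\to1$ in $C^\infty$, uniformly in $w$. The total curvature is $2\pi$, so $\gamma_f$ is simple and $\Omega_f$ is strictly convex.
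\item $\|\Lambda-N\|=O(\e^2)$, so $\sigma_{2n-1}$ and $\sigma_{2n}$ lie within $O(\e^2)$ of $n$.
\item By dominated convergence, $\kappa_f\in C^\infty(\T)$ and each $\sigma_j$ are continuous with respect to coordinatewise convergence of $w$.
\end{itemize}

\section{Pairs of eigenvalues}\label{sec:pairs}

\noindent We want to obtain bounds on derivatives from Cauchy's estimates. We therefore replace $\bar w$ by an independent variable $\tilde w$, ranging over the conjugate ball, and $\bar\beta$ by $\tilde\beta=\beta(\tilde w)$. Points with $\tilde w=\bar w$ will be called \emph{real}. Recall that a bounded map into $\ell^\infty$ with holomorphic components is holomorphic.

Put
\[
G=\bigl(\sqrt{mn}\,\e^{m+n}\beta_{mn}\bigr),\qquad \tilde G=\bigl(\sqrt{mn}\,\e^{m+n}\tilde\beta_{mn}\bigr).
\]
The operator $\cG=N^{1/2}BN^{-1/2}$ maps positive Fourier modes to negative ones by $G$, and negative modes to positive ones by $\tilde G$. It is conjugate to $-\cG$ by the sign of $D$, and it has the same nonzero eigenvalues as $B$. Hence $(1\pm\cG)^{-1}$ and $(1-G\tilde G)^{-1}$ are uniformly bounded in both settings; in setting (II) we apply Lemma~\ref{lem:DN} to $f_0$ and shrink the ball. Finally, put
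\[
\mathbf a_n=(\sqrt m\,\e^m\beta_{mn})_{m\ge1},\qquad \tilde{\mathbf a}_n=(\sqrt m\,\e^m\tilde\beta_{mn})_{m\ge1},\qquad U_n=\{|\sigma-n|<1/4\}.
\]

\begin{prop}\label{prop:pairs}
There are holomorphic functions $\mu_n,\tau_n$ of $(w,\tilde w)$, defined for all $n\ge1$ in setting \textup{(I)} and for all large $n$ in setting \textup{(II)}, with the following properties. At real points, $\Lambda_f$ has exactly two eigenvalues $\sigma,\sigma'$ in $[n-\frac12,n+\frac12]$, they lie in $U_n$, and
\[
\mu_n=(\sigma-n)+(\sigma'-n),\qquad \tau_n=(\sigma-n)^2+(\sigma'-n)^2 .
\]
In both settings
\begin{equation}\label{eq:tau}
\tau_n=8n^4\e^{4n}\bigl(\beta_{nn}\tilde\beta_{nn}+O(\e^2n^{-7})\bigr).
\end{equation}
In setting \textup{(I)}, for $n\ge2$,
\begin{equation}\label{eq:muI}
\mu_n=4n^2\,\frac{n+1}{n-1}\,\e^{2n+2}\bigl(w_{n+1}\tilde w_{n+1}+O(\e^2n^{-6})\bigr).
\end{equation}
In setting \textup{(II)}, as $n\to\infty$,
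\begin{equation}\label{eq:muII}
\mu_n=4n^2\e^{2n}\bigl(\tilde{\mathbf a}_n^{\,T}(1-G\tilde G)^{-1}\mathbf a_n+o(n^{-6})\bigr).
\end{equation}
All estimates are uniform in $(w,\tilde w)$. In setting \textup{(I)} the constants are absolute.
\end{prop}

\begin{proof}
Let $R(\sigma)=(N+\sigma)(N-\sigma)^{-1}$. This is the diagonal operator with entry $t_m(\sigma)=(m+\sigma)/(m-\sigma)$ at $\zeta^{\pm m}$. At real points Lemma~\ref{lem:DN} gives
\[
1+(N-\sigma)^{-1}(\Lambda-N)=(1-RB)(1+B)^{-1}.
\]
So $\det(1-R\cG)=\det(1-RB)$ is a nonzero constant multiple of the perturbation determinant of $\Lambda$ relative to $N$. Its order at $\sigma$ is therefore the multiplicity of $\sigma$ for $\Lambda$ minus its multiplicity for $N$ \cite[Ch.~IV, \S3]{GK}.

Let $P_n$ be the projection onto the span of $\zeta^{\pm n}$ and let $R_n=R(1-P_n)$, which is holomorphic on $\overline{U_n}$. We have $t_m+1=2m/(m-\sigma)$. This is at most $8m$ in modulus outside $U_m$, and it tends to $0$ as $\sigma\to\infty$ for fixed $m$. Consider $R\cG$ outside $\bigcup U_m$, and $R_n\cG$ on $\overline{U_n}$. In setting (I) both are $O(\e^2)$ in trace norm. In either setting both tend to $-\cG$ in trace norm as $\sigma\to\infty$, uniformly in $(w,\tilde w)$, by dominated convergence. Hence, for the values of $n$ in the statement, $(1-R_n\cG)^{-1}$ is uniformly bounded on $\overline{U_n}$, and at real points $\Lambda$ has no eigenvalue in $[n-\frac12,n+\frac12]\smallsetminus U_n$.

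On $\overline{U_n}$ we factor
\[
\det(1-R\cG)=\det(1-R_n\cG)\det(1-t_nE_n),\qquad E_n(\sigma)=P_n\cG(1-R_n\cG)^{-1}P_n,
\]
where $E_n$ is regarded as a $2\times2$ matrix. Write
\[
E_n=P_n\cG P_n+E_n',\qquad E_n'=P_n\cG(1-R_n\cG)^{-1}R_n\cG P_n .
\]
The matrix $P_n\cG P_n$ is off-diagonal, with entries $n\e^{2n}\beta_{nn}$ and $n\e^{2n}\tilde\beta_{nn}$. Since $\beta$ and $\tilde\beta$ are bounded in $\cA$,
\[
\|P_n\cG P_n\|\le Cn^{-2}\e^{2n},\qquad \|P_n\cG\|+\|N\cG P_n\|\le Cn^{-5/2}\e^{n+1},\qquad \|E_n'\|\le Cn^{-5}\e^{2n+2}.
\]
In particular $\|t_nE_n\|\le Cn^{-1}\e^{2n}\le1/2$ on $\partial U_n$. Thus $\det(1-t_nE_n)$ has the single-valued logarithm $-\sum_j\Tr(t_nE_n)^j/j$ on $\partial U_n$. Its winding number is zero, so at real points $\Lambda$ has exactly two eigenvalues in $U_n$. The argument principle and an integration by parts give
\begin{equation}\label{eq:res}
\mu_n=\sum_{j\ge1}\frac1j\Res_{\sigma=n}\Tr(t_nE_n)^j,\qquad
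\tau_n=\sum_{j\ge1}\frac2j\Res_{\sigma=n}\,(\sigma-n)\Tr(t_nE_n)^j .
\end{equation}
We take these formulas as the definition at all $(w,\tilde w)$.

The residue of $t_n$ is $-2n$. In the series for $\mu_n$ we compute the term $j=1$ and estimate the others on $\partial U_n$. In the series for $\tau_n$ the term $j=1$ vanishes; we compute the term $j=2$ and estimate the others. This gives
\[
\mu_n=-2n\Tr E_n'(n)+O(n^{-2}\e^{4n}),\qquad \tau_n=4n^2\Tr\bigl(E_n(n)^2\bigr)+O(n^{-3}\e^{6n}).
\]
Since $\Tr(E_n(n)^2)=2n^2\e^{4n}\beta_{nn}\tilde\beta_{nn}+O(n^{-7}\e^{4n+2})$, we obtain \eqref{eq:tau}.

In setting (I) we have $(1-R_n\cG)^{-1}=1+O(\e^2)$, so
\[
\Tr E_n'(n)=2\sum_{m\ne n}\frac{m+n}{m-n}\,mn\,\e^{2m+2n}\beta_{mn}\tilde\beta_{mn}+O(n^{-5}\e^{2n+4}).
\]
The terms with $m\ge2$ can be absorbed in the error. For $n\ge2$ the term $m=1$ yields \eqref{eq:muI}, because $n^2\e^{2n-2}\le C\e^2$.

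In setting (II), dominated convergence gives $\|(R_n+1)\cG P_n\|=o(n^{-5/2}\e^n)$. Hence
\[
E_n'(n)=-P_n\cG(1+\cG)^{-1}\cG P_n+o(n^{-5}\e^{2n}).
\]
Write $(1+\cG)^{-1}=(1-\cG^2)^{-1}-\cG(1-\cG^2)^{-1}$. The second summand contributes only off-diagonal entries. The first contributes the $(n,n)$ entries of $\tilde G(1-G\tilde G)^{-1}G$ and of its transpose, each of which equals $n\e^{2n}\tilde{\mathbf a}_n^{\,T}(1-G\tilde G)^{-1}\mathbf a_n$. This proves \eqref{eq:muII}.
\end{proof}

There is one relation among the pairs. It is a form of the theorem of Edward and Wu \cite{EW} that the determinant of $\Lambda$ equals the perimeter, and it has a short proof here.

\begin{lem}\label{lem:product}
At real points of setting \textup{(I)}, $\prod_{n\ge1}(\sigma_{2n-1}\sigma_{2n}/n^2)=1$.
\end{lem}

\begin{proof}
The function $\mathcal L(\sigma)=-\sum_j\Tr(R\cG)^j/j$ is a holomorphic logarithm of $\det(1-R\cG)$ outside $\bigcup U_n$. By the argument principle and the residue theorem,
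\[
\sum_{n\le m}\log\frac{\sigma_{2n-1}\sigma_{2n}}{n^2}
=-\sum_{n\le m}\frac1{2\pi i}\oint_{\partial U_n}\mathcal L\,\frac{d\sigma}\sigma
=\mathcal L(0)-\frac1{2\pi i}\oint_{|\sigma|=m+1/2}\mathcal L\,\frac{d\sigma}\sigma .
\]
As $m\to\infty$, the right side tends to $\sum_j\bigl(\Tr(-\cG)^j-\Tr\cG^j\bigr)/j$. This is zero, because odd powers of $\cG$ have trace zero.
\end{proof}

\section{The deformation theorem}\label{sec:def}

\begin{thm}\label{thm:dense}
Let $\Omega$ be a simply connected smooth domain and let $\mathcal U$ be a $C^\infty$ neighborhood of $\Omega$. Then $\mathcal U$ contains a real-analytic family of domains, parametrized by an open ball in an infinite-dimensional Banach space, whose members have real-analytic boundary, are pairwise noncongruent, and all have the same Steklov spectrum.
\end{thm}

We first choose a base point and solve a linear problem. Let $\varphi$ be an orientation-preserving real-analytic diffeomorphism of $\T$. For $\e<1$ close to $1$, it extends to an injective holomorphic function without zeros near $\{\e\le|\zeta|\le1\}$, and this extension maps $\{\e\le|\zeta|<1\}$ into $\DD$. Fix such an $\e$ and put
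\begin{equation}\label{eq:c}
c(\lambda)=\frac{\e^2\lambda\,\varphi'(\e\lambda)\,\overline{\varphi'(\e)}}{\bigl(1-\varphi(\e\lambda)\overline{\varphi(\e)}\,\bigr)^2},\qquad\lambda\in\T .
\end{equation}
Note that $c(1)>0$.

\begin{lem}\label{lem:generic}
After an arbitrarily small perturbation of $\varphi$ that preserves these properties,
\begin{equation}\label{eq:generic}
c(\lambda)\ne\overline{c(\bar\lambda)}\qquad\text{for all }\lambda\in\T\smallsetminus\{1\}.
\end{equation}
\end{lem}

\begin{proof}
Let $\mathcal V$ be the real vector space of Laurent polynomials with exponents in $[-6,6]$ that are real on $\T$. The values and first derivatives of an element of $\mathcal V$ can be prescribed at any three distinct points of $\DD\smallsetminus\{0\}$. To see this, apply Hermite interpolation at these points and at their reflections in $\T$, with reflected data, and then symmetrize.

For small $\psi\in\mathcal V$, the map $\varphi_\psi=\varphi\exp(i\psi\circ\varphi)$ has the properties required of $\varphi$. Let $c_\psi$ be the corresponding function \eqref{eq:c}. If $\lambda\ne\pm1$, we can vary $\psi$ so as to move $\varphi_\psi'(\e\lambda)$ in any complex direction while fixing $\varphi_\psi$ at $\e\lambda,\e\bar\lambda,\e$ and $\varphi_\psi'$ at $\e\bar\lambda,\e$. So $(\psi,\lambda)\mapsto c_\psi(\lambda)-\overline{c_\psi(\bar\lambda)}$ is a submersion to $\C$ for $\lambda\ne\pm1$. Its zero set is a manifold of dimension $\dim\mathcal V-1$, whose projection to $\mathcal V$ has measure zero. In the same way $\psi\mapsto\Im c_\psi(-1)$ is a submersion, so its zero set has measure zero. Choose $\psi$ outside these two null sets.
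\end{proof}

For a smooth function $a$ on $\T$, let $[a]$ be the convolution operator on $\ell^\infty(\Z)$ with \emph{symbol} $a$, meaning that it multiplies the sequence $(\lambda^n)_n$ by $a(\lambda)$. Its kernel is summable, and is real if $a(\lambda)=\overline{a(\bar\lambda)}$.

\begin{lem}\label{lem:linear}
If \eqref{eq:generic} holds, then the real-linear map
\[
L:\ell^\infty(\Z,\C)\to\ell^\infty(\Z,\R^2),\qquad Lu=\bigl(\Re([c]u)_n,\ \Re u_{2n}\bigr)_{n\in\Z},
\]
has a bounded right inverse, and its kernel contains an infinite-dimensional space of almost periodic sequences.
\end{lem}

\begin{proof}
Write $c=c_1+ic_2$, where $c_1(\lambda)=\frac12(c(\lambda)+\overline{c(\bar\lambda)})$. Then $[c_1]$ and $[c_2]$ are real, $c_1(1)>0$, and $c_2$ vanishes only at $\lambda=1$. For $u=x+iy$ we have $\Re[c]u=[c_1]x-[c_2]y$. The second component of $Lu$ can be prescribed by choosing the even entries of $x$. It therefore suffices to solve
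\[
[c_1]x-[c_2]y=g,\qquad x_{2n}=0\quad(n\in\Z),
\]
boundedly and linearly in the real sequence $g$.

Choose a smooth real cutoff $\vartheta(\lambda)=\vartheta(\bar\lambda)$, equal to $1$ near $\lambda=1$ and supported where $\Re\lambda>0$ and $c_1\ne0$. Let $(Mx)_n=(-1)^nx_n$ and put $x=(1-M)[\vartheta/c_1]g$. The even entries of $x$ vanish, and
\[
[c_1]x-g=[\vartheta-1]g-[a]Mg,\qquad a(\lambda)=c_1(\lambda)\vartheta(-\lambda)/c_1(-\lambda).
\]
Both $\vartheta-1$ and $a$ vanish near $\lambda=1$. So we may take $y=[(\vartheta-1)/c_2]g-[a/c_2]Mg$.

For $0<\xi<\pi/2$, the sequence $x_n=(1-(-1)^n)\cos n\xi$ is a combination of four sequences $(\lambda^n)$ with $\lambda\ne1$. Hence $[c_2]y=[c_1]x$ has a real solution that is a combination of the same four sequences. The resulting elements $x+iy$ of $\ker L$ are linearly independent.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
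\emph{Step 1: the base point.} Let $\varphi=\chi_\Omega\circ\gamma$ as in the proof of Lemma~\ref{lem:coord}. Up to a rigid motion $\gamma=\Psi\circ\varphi$, where $\log\Psi'$ is holomorphic on $\DD$ and has real part $\log|(\varphi^{-1})'|$ on $\T$. This formula assigns a unit-speed curve to every orientation-preserving diffeomorphism, continuously in $C^\infty$, and being simple is an open condition. After a small change of $\Omega$ within $\mathcal U$, we may therefore assume that $\varphi$ is real-analytic and that \eqref{eq:generic} holds for some $\e$ as above.

Weld $\varphi=\chi\circ f_0$, so that $\Omega=\Omega_{f_0}$. The formula $f_0=\chi^{-1}\circ\varphi$ continues $f_0$ univalently to a neighborhood of $\{|\zeta|\ge\e\}$. We are thus in setting (II).

Let $z^0\in\ell^\infty(\Z)$ be the constant sequence with value $f_0'(\e)\ne0$. For small $\delta>0$, and for $z,\tilde z$ in the unit balls of $\ell^\infty(\Z)$ about $z^0,\bar z^0$, put
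\[
w_k=w_k^0+\delta k^{-3}z_k,\qquad \tilde w_k=\bar w_k^0+\delta k^{-3}\tilde z_k\qquad(k\ge2).
\]
The entries with $k\le1$ are dummy variables. If $\delta$ is small, then at all real points $\gamma_f$ is simple and $\Omega_f\in\mathcal U$. Define
\[
\Phi(z,\tilde z)=\left(\frac{n^4\mu_n}{4\delta^2\e^{2n}},\ \frac{8n^2\tau_n}{\delta^2\e^{4n}}\right)_{n\ge n_0}.
\]

\emph{Step 2: a translation-invariant model.} Let $Z=\sum_{m,n\ge1}(m+n)^{-3}z_{m+n}X^mY^n$. By \eqref{eq:betaII}, $\beta=\beta^0+\delta AZ+O(\delta^2)$ in $\cA$, where
\[
(AZ)_{mn}=\sum_{i<m,\ j<n}A_{ij}\,\frac{z_{m+n-i-j}}{(m+n-i-j)^3}.
\]
Define convolution operators by
\[
(T_mz)_n=\sum_{i<m,\ j\ge0}A_{ij}z_{n+m-i-j},\qquad (Tz)_n=\sum_{i,j\ge0}A_{ij}z_{n-i-j}.
\]
In the sum for $(AZ)_{mn}$ we have $(m+n)/(m+n-i-j)\le1+i+j$, and $A_{ij}$ decays exponentially. By dominated convergence, as $n\to\infty$,
\[
n^3(AZ)_{mn}-(T_mz)_n\to0\quad\text{for each }m,\qquad (2n)^3(AZ)_{nn}-(Tz)_{2n}\to0,
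\]
uniformly in $z$. The first difference is also bounded independently of $m$ and $n$. Put $(Sz)_n=(\sqrt m\,\e^m(T_mz)_n)_{m\ge1}\in\ell^2$. Since $\beta^0$ decays exponentially,
\[
n^3\mathbf a_n/\delta=(Sz)_n+O(\delta)+o(1),\qquad (2n)^3\beta_{nn}/\delta=(Tz)_{2n}+O(\delta)+o(1).
\]
Here $O(\delta)$ is uniform in $n$, the term $o(1)$ tends to zero as $n\to\infty$ for fixed $\delta$, and both are uniform in $z$. The conjugate formulas hold for $\tilde z$. Moreover $(1-G\tilde G)^{-1}=\Gamma^{-1}+O(\delta)$, where $\Gamma=1-G^0\overline{G^0}$ is Hermitian and $G^0$ is the matrix $G$ of $f_0$.

Let $\Phi^0$ be the real quadratic map
\[
\Phi^0(z)=\bigl(\langle\Gamma^{-1}(Sz)_n,(Sz)_n\rangle,\ |(Tz)_{2n}|^2\bigr)_{n\in\Z},
\]
extended holomorphically to $(z,\tilde z)$. It depends on neither $\delta$ nor $n_0$. By \eqref{eq:tau} and \eqref{eq:muII}, if we choose first $\delta$ small and then $n_0$ large, $\Phi$ is a bounded holomorphic map into $\ell^\infty$ that is uniformly as close as we please to the components $n\ge n_0$ of $\Phi^0$. By Cauchy's estimates, the same is true of the derivatives at $z^0$. From now on we restrict both maps to real points.

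\emph{Step 3: the derivative of the model.} Let $\eta=\e\lambda$ with $\lambda\in\T$. The symbol of $T$ is $A(1/\lambda,1/\lambda)=1/f_0'(\eta)$. So $T$ is invertible and $Tz^0$ is the constant sequence $1$. With $X=\e/\zeta$, the symbols $\hat T_m$ of the $T_m$ satisfy
\[
\sum_{m\ge1}\hat T_m(\lambda)X^m=A(X,1/\lambda)\frac{\lambda X}{1-\lambda X}=\frac{\eta}{f_0(\zeta)-f_0(\eta)}=\eta\sum_{m\ge1}\frac{F_m'(f_0(\eta))}{m}\zeta^{-m}.
\]
The last equality comes from differentiating \eqref{eq:faber} with respect to $p$. Thus the $\ell^2$-valued symbol of $S$ is $\eta\,\mathbf e(f_0(\eta))$, where $\mathbf e=(e_m)_{m\ge1}$ and $e_m=F_m'/\sqrt m$.

Consider the Bergman space of $K_{f_0}$ with the measure $dA/\pi$. By \eqref{eq:stokes}, the inner products of the $e_m$ in this space are
\[
\langle e_m,e_l\rangle=(ml)^{-1/2}\langle D(F_m\circ f_0),F_l\circ f_0\rangle=\Gamma_{ml}.
\]
The matrix $\Gamma$ is bounded and invertible, and polynomials are dense in the Bergman space of a Jordan domain. So $(e_m)$ is a Riesz basis, and $\langle\Gamma^{-1}\mathbf e(p),\mathbf e(p')\rangle$ is the Bergman kernel. That is,
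\[
\langle\Gamma^{-1}\mathbf e(p),\mathbf e(p')\rangle=\frac{\chi'(p)\overline{\chi'(p')}}{\bigl(1-\chi(p)\overline{\chi(p')}\,\bigr)^2}.
\]
The map $u\mapsto(\langle\Gamma^{-1}(ST^{-1}u)_n,(Sz^0)_n\rangle)_n$ is a convolution with summable kernel. Since $\chi\circ f_0=\varphi$, its symbol is
\[
\eta f_0'(\eta)\,\overline{\e f_0'(\e)}\,\bigl\langle\Gamma^{-1}\mathbf e(f_0(\eta)),\mathbf e(f_0(\e))\bigr\rangle=c(\lambda).
\]
Therefore $d\Phi^0(z^0)=2LT^{-1}$. We also see that $w^0$ is not a real sequence. If it were, $A$, $\Gamma$ and hence $[c]$ would be real, contrary to \eqref{eq:generic}.

\emph{Step 4: the large eigenvalues.} By Lemma~\ref{lem:linear}, $d\Phi^0(z^0)$ has a right inverse, of norm $C_0$ say, and its kernel contains an infinite-dimensional space $\mathcal E$ of almost periodic sequences. Both facts persist when we keep only the components $n\ge n_0$. Choose $\delta$ and $n_0$ so that $d\Phi=d\Phi(z^0)$ is within $1/(8C_0)$ of this truncated operator. By a Neumann series, $d\Phi$ has a right inverse $Q$ of norm at most $2C_0$.

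For $z\in\mathcal E$, the vector $z-Q\,d\Phi\,z$ lies in $\ker d\Phi$ and is within $\|z\|/4$ of $z$. An almost periodic sequence has the same supremum over $k\ge2$ as over $\Z$. So these vectors still form an infinite-dimensional space after the dummy variables are discarded.

Regarded as a function of $(z_k)_{k\ge2}$, the map $\Phi$ thus has at $z^0$ a derivative with a bounded right inverse and an infinite-dimensional kernel. By the implicit function theorem, its level set through $z^0$ is, near $z^0$, an infinite-dimensional real-analytic Banach manifold $\mathcal M$. We take $\mathcal M$ connected and contained in $\{\|z-z^0\|<|f_0'(\e)|/10\}$. By Proposition~\ref{prop:pairs}, the eigenvalues above $n_0-\frac12$ are constant on $\mathcal M$.

\emph{Step 5: the remaining eigenvalues.} The number $n_0-\frac12$ is never an eigenvalue. So the number $m$ of eigenvalues below it is constant on $\mathcal M$, and their first $m$ power sums are real-analytic functions, by Lemma~\ref{lem:DN} and the Riesz projection formula. Choose a point of $\mathcal M$ where the differentials of these $m$ functions have the largest rank $r$ that occurs on $\mathcal M$. Choose $r$ of the functions whose differentials are independent there. Near that point their common level set is a submanifold of codimension $r$. By maximality of $r$, the differentials of the other functions vanish on its tangent spaces. Hence the whole spectrum is constant on a coordinate ball of this infinite-dimensional submanifold.

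\emph{Step 6: noncongruence.} Suppose that two points of $\mathcal M$, with sequences $w$ and $w'$, give congruent domains. By Lemma~\ref{lem:coord}, $w'=(\omega^kw_k)$ or $w'=(\omega^k\bar w_k)$. Now $k^3w_k/\delta=z_k+o(1)$, and likewise for $w'$. So for large $k$ the arguments of $w_k$ and $w_k'$ are within $1/8$ of that of $f_0'(\e)$. In either case all large powers of $\omega$ lie in one arc of length $1/2$, which forces $\omega=1$. The alternative $w'=\bar w$ is impossible for small $\delta$, because $w^0$ is not real. Hence $w'=w$.
\end{proof}

\section{Examples}\label{sec:ex}

\subsection{Convex domains whose isospectral class is a union of tori}

Near the disk we can treat all eigenvalues at once, and Lemma~\ref{lem:apriori} then shows that no isospectral domain has been missed.

\begin{thm}\label{thm:tori}
Every $C^\infty$ neighborhood $\mathcal U$ of the unit disk contains a domain $\Omega$ with the following property. The set of congruence classes of smooth domains with the Steklov spectrum of $\Omega$ is homeomorphic, in the $C^\infty$ topology, to $\T^\N\times\{\pm1\}^\N$. All these domains lie in $\mathcal U$, are strictly convex, and have real-analytic boundary.
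\end{thm}

\begin{proof}
\emph{Step 1: the equations.} Let $\delta>0$ be small and put $\e=\delta^5$. Define
\begin{gather*}
r_2=\delta^2,\qquad r_3=\delta,\qquad r_k=\delta^2k^{-3}\quad(k\ge5\text{ odd}),\\
r_4=r_2^2/2,\qquad r_6=r_3^2,\qquad r_{2n}=2r_3r_{2n-3}\quad(n\ge4).
\end{gather*}
Then $C^{-1}\delta^4\le k^3r_k\le C\delta$. All implied constants in this proof are absolute. Write $w_k=r_kz_k$ and $\tilde w_k=r_k\tilde z_k$, with $z$ and $\tilde z$ in the ball of radius $3$ in $\ell^\infty$. For small $\delta$ we are in setting (I), and at real points $\Omega_f$ is a strictly convex real-analytic domain in $\mathcal U$.

Put $q_2(z)=z_2^2$ and $q_n(z)=z_3z_{2n-3}$ for $n\ge3$. We claim that
\begin{equation}\label{eq:diag}
\beta_{nn}=r_{2n}\bigl(z_{2n}+q_n(z)+O(\delta)\bigr)\qquad(n\ge2).
\end{equation}
For $n=2$ this holds with no error term. For $n\ge3$ write $W=W_3+W'$, where $W_3=w_3(X^2Y+XY^2)$ and $\|W'\|=O(\delta^2)$. In $\cA$ we have
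\[
\beta=W+\tfrac12W_3^2+W_3W'+\tfrac13W_3^3+O(\delta^4).
\]
The coefficient of $X^nY^n$ in the displayed terms is $w_6+w_3^2$ for $n=3$, and $w_{2n}+2w_3w_{2n-3}$ for $n\ge4$. Since $r_{2n}\ge C^{-1}\delta^3n^{-3}$ for $n\ge3$, the claim follows.

For $n\ge2$ we normalize the functions of Proposition~\ref{prop:pairs} by
\[
I_2=\frac{\tau_1}{8\e^4r_2^2},\qquad I_{n+1}=\frac{(n-1)\mu_n}{4n^2(n+1)\e^{2n+2}r_{n+1}^2},\qquad J_n=\frac{\tau_n}{8n^4\e^{4n}r_{2n}^2}.
\]
Since $\e^2\delta^{-8}=\delta^2$, equations \eqref{eq:tau}, \eqref{eq:muI} and \eqref{eq:diag} give
\begin{equation}\label{eq:IJ}
I_k=z_k\tilde z_k+O(\delta),\qquad J_n=\bigl(z_{2n}+q_n(z)\bigr)\bigl(\tilde z_{2n}+q_n(\tilde z)\bigr)+O(\delta).
\end{equation}
We shall solve, at real points, the system
\begin{equation}\label{eq:system}
I_k=1\quad(k\ge2),\qquad J_n=2\quad(n\ge2).
\end{equation}
All its solutions have the same spectrum. Indeed, the system prescribes $\mu_n$ and $\tau_n$ for $n\ge2$, hence $\sigma_j$ for $j\ge3$. It then prescribes $\sigma_1\sigma_2$, by Lemma~\ref{lem:product}. Finally it prescribes $\sigma_1+\sigma_2$, which is close to $2$ and satisfies $(\sigma_1+\sigma_2-1)^2=\tau_1+2\sigma_1\sigma_2-1$.

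\emph{Step 2: the solutions.} Choose phases $\lambda=(\lambda_3,\lambda_5,\dots)\in\T^\N$ and signs $s=(s_2,s_3,\dots)\in\{\pm1\}^\N$, and set $\lambda_2=1$. In terms of unknown bounded sequences $x=(x_k)_{k\ge2}$ and $y=(y_n)_{n\ge2}$, put
\begin{equation}\label{eq:ansatz}
z_k=\lambda_ke^{x_k}\quad(k=2\text{ or }k\text{ odd}),\qquad z_{2n}=q_n(\lambda)\,e^{x_{2n}+is_n(\pi/2-y_n)}\quad(n\ge2).
\end{equation}
Define $\tilde z$ by the same formulas with $(\bar\lambda,-s)$ in place of $(\lambda,s)$. Real $(x,y)$ then give real points. Let $\xi_2=2x_2$ and $\xi_n=x_3+x_{2n-3}$ for $n\ge3$. By \eqref{eq:IJ}, on the complex ball of radius $1/2$ the holomorphic map $\Theta(x,y)=((I_k-1)_k,(J_n-2)_n)$ differs by $O(\delta)$ from
\[
\Theta^0(x,y)=\Bigl((e^{2x_k}-1)_k,\ (e^{2x_{2n}}+e^{2\xi_n}+2e^{x_{2n}+\xi_n}\sin y_n-2)_n\Bigr).
\]
The map $\Theta^0$ is independent of $\delta,\lambda,s$ and vanishes at $0$. Its derivative there is $L_0(x,y)=2((x_k)_k,(x_{2n}+\xi_n+y_n)_n)$, which is invertible on $\ell^\infty\times\ell^\infty$.

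Fix $\varrho<1/4$ such that $\|1-L_0^{-1}d\Theta^0\|\le1/4$ on the closed ball of radius $\varrho$. By Cauchy's estimates, for small $\delta$ the map $\mathrm{id}-L_0^{-1}\Theta$ is a contraction of the real closed ball of radius $\varrho$ into itself, for all $(\lambda,s)$. So $\Theta$ has exactly one zero in that ball. Let $\Omega_{\lambda,s}$ be the corresponding domain. These domains are mutually isospectral, and we take $\Omega$ to be any one of them.

In the product topology the real ball is compact, and each component of $\Theta$ is jointly continuous in $(x,y,\lambda,s)$ by the last remark of Section~\ref{sec:weld}. The unique zero therefore has closed graph, so it depends continuously on $(\lambda,s)$. By the same remark, $(\lambda,s)\mapsto\Omega_{\lambda,s}$ is continuous into the $C^\infty$ topology.

\emph{Step 3: there are no other isospectral domains.} Consider any smooth domain with the spectrum of $\Omega$. By \cite{GPPS} its boundary is connected and has length $2\pi$. So it is of the form $\Omega_f$, and we define $z$ by $v_k=\e^kr_kz_k$.

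Put $\mu_n=\sigma_{2n-1}+\sigma_{2n}-2n$ for $n\ge1$, computed from the common spectrum. For $n\ge2$, \eqref{eq:system} gives
\[
0<\mu_n\le12n^2\e^{2n+2}r_{n+1}^2,\qquad \mu_{n+1}/\mu_n=O(\e^2\delta^{-6})=O(\delta^4).
\]
Hence $\sum_{j\ge n}\mu_j\le\frac43\mu_n$, and Lemma~\ref{lem:apriori} yields $|z_{n+1}|\le2$ for $n\ge2$. Next, $\sum_{n\ge2}(\mu_n+\tau_n)=O(\e^6)$, so Lemma~\ref{lem:product}, applied to $\Omega$, gives $\sigma_1\sigma_2=1+O(\e^6)$. Therefore
\[
\mu_1=\sigma_1\sigma_2-1-(\sigma_1-1)(\sigma_2-1)\le\tfrac12\tau_1+O(\e^6)=4\e^4r_2^2+O(\e^6),
\]
and Lemma~\ref{lem:apriori} yields $|z_2|\le2$.

Thus $z$ lies in the ball of Step 1, and it satisfies \eqref{eq:system}. By \eqref{eq:IJ},
\[
|z_k|=1+O(\delta),\qquad \Re\bigl(z_{2n}\overline{q_n(z)}\,\bigr)=O(\delta).
\]
By Lemma~\ref{lem:coord}(2) we may assume $z_2>0$. Then $z$ has the form \eqref{eq:ansatz} for some $(\lambda,s)$ and some real $(x,y)=O(\delta)$. By the uniqueness in Step 2, $\Omega_f$ is congruent to $\Omega_{\lambda,s}$.

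\emph{Step 4: congruences.} The solution $z$ determines $(\lambda,s)$. Since $z_2>0$, only $\omega=\pm1$ can occur in Lemma~\ref{lem:coord}(2). The substitutions $z_k\mapsto(-1)^kz_k$ and $z_k\mapsto\bar z_k$ preserve the spectrum and leave $(x,y)$ unchanged. They act on the parameters by $(\lambda,s)\mapsto(-\lambda,s)$ and $(\lambda,s)\mapsto(\bar\lambda,-s)$. So the congruence classes correspond bijectively to the parameters with $s_2=1$, taken modulo $\lambda\mapsto-\lambda$. The coordinates
\[
(\lambda_3^2,\ \lambda_5/\lambda_3,\ \lambda_7/\lambda_3,\dots),\qquad(s_3,s_4,\dots)
\]
identify this quotient with $\T^\N\times\{\pm1\}^\N$. We have obtained a continuous bijection from a compact space onto a Hausdorff space, which is a homeomorphism.
\end{proof}

\subsection{Plane domains with isospectral sloshing problems}

As in the planar examples of \cite{GHW}, we take $\rho=0$ on the straight part of the boundary and $\rho=1$ on the curved part. The unit half-disk then has spectrum $0,1,2,\dots$. Although the disk is determined by its Steklov spectrum, the half-disk is far from being determined by its sloshing spectrum.

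\begin{thm}\label{thm:slosh}
There is a continuous family of pairwise noncongruent convex domains, parametrized by an open subset of $\ell^\infty(\N,\R)$, each bounded by a line segment and a real-analytic arc, and each with sloshing spectrum $0,1,2,\dots$.
\end{thm}

\begin{proof}
We work in setting (I), with $\tilde w=w$ and $\|w\|<2\e$. If $w$ is a real sequence, then $\Omega_f$ has a reflection symmetry that acts on the boundary by $\theta\mapsto-\theta$. The sloshing spectrum of either half of $\Omega_f$ is the spectrum of $\Lambda_f$ on even functions.

For complex $w=\tilde w$ the operator $\cG$ still preserves the even functions, on which it acts by $G$. Repeat the proof of Proposition~\ref{prop:pairs} on this subspace. Now $P_n$ has rank one and $P_n\cG P_n=n\e^{2n}\beta_{nn}$. The first series in \eqref{eq:res} defines a holomorphic function
\[
\mu_n^{\mathrm{ev}}=-2n^2\e^{2n}\bigl(\beta_{nn}+O(\e^2n^{-4})\bigr),
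\]
and for real sequences $w$ the $n$th positive even eigenvalue is $n+\mu_n^{\mathrm{ev}}$. Since $\beta=W+O(\e^2)$ in $\cA$,
\[
-4n\e^{-2n}\mu_n^{\mathrm{ev}}=(2n)^3w_{2n}+O(\e^2)
\]
uniformly in $n\ge1$. By Cauchy's estimates, the error has derivative $O(\e)$ on $\|w\|\le\e$. Let $\e$ be small, and choose any real odd coefficients with $\sup k^3|w_k|<\e$. The contraction principle gives unique real even coefficients of norm at most $\e$ for which every $\mu_n^{\mathrm{ev}}$ vanishes, and they depend continuously on the odd ones.

Restrict to $w_3,w_5>0$. A congruence between two of the half-domains preserves the straight side, so it extends to the doubles. In Lemma~\ref{lem:coord}(2) we then have $\omega^3=\omega^5=1$. Hence $\omega=1$ and the parameters agree.
\end{proof}

\section{Isospectral density functions}\label{sec:density}

\noindent Call two densities on $\T$ \emph{equivalent} if a conformal or anticonformal automorphism of $\DD$ carries one of the measures $\rho\,d\theta$ to the other. Equivalent densities are trivially isospectral. A density need not come from an embedded plane domain, but the proof of Theorem~\ref{thm:dense} does not require this.

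\begin{thm}\label{thm:density}
Every $C^\infty$ neighborhood of a positive smooth density on $\T$ contains a continuous family $(\rho_t)$ of pairwise inequivalent real-analytic densities, parametrized by an open ball in an infinite-dimensional Banach space, such that $\Stek(\DD,\rho_t)$ is independent of $t$.
\end{thm}

\begin{proof}
After scaling, the given density is $|(\varphi^{-1})'|$ for an orientation-preserving diffeomorphism $\varphi$ of $\T$. Apply the proof of Theorem~\ref{thm:dense} to this $\varphi$. Simplicity of $\gamma_f$ was used there only to define $\Omega_f$. We obtain a nearby diffeomorphism $\chi\circ f_0$ and a family of maps $f$, as close to $f_0$ as we wish, for which the operators $\Lambda_f$ are isospectral. No two of their coefficient sequences are related as in Lemma~\ref{lem:coord}(2).

Let $\chi_f:K_f\to\DD$ be the Riemann map that vanishes at $\chi^{-1}(0)$ and whose derivative there has the same argument as that of $\chi$. Put $\varphi_f=\chi_f\circ f|_\T$ and $\rho_f=|(\varphi_f^{-1})'|$. This density is real-analytic. It depends continuously on $f$ in $C^\infty$, because the normalized Riemann map depends continuously on a smooth boundary curve. By conformal invariance, $\Stek(\DD,\rho_f)$ is the spectrum of $\Lambda_f$.

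An equivalence between $\rho_f$ and $\rho_g$ induces a conformal or anticonformal map $K_f\to K_g$ with boundary values $f(\zeta)\mapsto g(\omega\zeta^{\pm1})$. The proof of Lemma~\ref{lem:coord}(2) shows that the coefficients of $f$ and $g$ are then related as in that lemma. Hence $f=g$.
\end{proof}

\end{document}
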